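\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\lsup}[1]{{}^{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Polystable $K$-types, unitarity, and the Aubert involution}
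\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field. We prove that the Aubert--Zelevinsky involution preserves the unitary dual of $G$. We also extend the unitarity criterion of Barbasch and Moy to all irreducible representations: each of them contains a representation of a parahoric subgroup of a special kind, and it is unitary if and only if the corresponding Hecke algebra module is unitary. No condition is imposed on the ramification of $G$, on the characteristic, or on the residual characteristic. Both results rest on a class of representations of Moy--Prasad groups that we call polystable. We determine their intertwining, and we show that their multiplicities determine Harish-Chandra characters, and more generally all invariant distributions, on every parahoric subgroup.
\end{abstract}

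\tableofcontents

\section{Introduction}

Much of what is known about positive-depth representations of a general reductive $p$-adic group $G$ goes back to Yu's construction \cite{Yu01}, and in particular to the intertwining of the representations of compact open subgroups that it supplies. Fintzen, Kaletha and Spice \cite{FKS} showed that this intertwining has the form predicted by Yu once the construction is twisted by a quadratic character, and they applied the result to Harish-Chandra characters. Together with \cite{KY17,Fin21,AFMO}, this transfers many questions about $G$ to Hecke algebras, as long as $G$ splits over a tame extension and $p$ does not divide the order of the Weyl group. The construction has since been recast \cite{FK26} and extended to small primes \cite{FS25,LNY26}, but outside that range it is not exhaustive in general.

In this paper we give up explicit formulas. In exchange we obtain, for every $G$ over every non-archimedean local field, a class of representations of Moy--Prasad groups whose intertwining can be determined and which control invariant distributions. We call them \emph{polystable}. Their properties are collected in Theorem \ref{thm:main}. We first describe the applications, which concern the unitary dual.

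Our first main result, Theorem \ref{thm:aubert}, is about the involution $V\mapsto\hat V$ on irreducible representations defined by Zelevinsky \cite{Zel80} for $\GL_n$, and by Aubert \cite{Aub95} and Schneider--Stuhler \cite{SS97} in general.
\begin{quote}
\emph{An irreducible smooth representation $V$ of $G$ is unitary if and only if $\hat V$ is unitary.}
\end{quote}
For $\GL_n$ this was conjectured by Bernstein \cite{Ber84} and proved by Tadi\'c \cite{Tad86} through the classification of the unitary dual. Barbasch and Moy \cite{BM89,BM93} proved it for Iwahori-spherical representations of split adjoint groups. The general statement is a long-standing conjecture, and we know of no earlier proof. A special case is that duals of tempered representations are unitary. This is predicted by Arthur's conjectures, and for quasi-split classical groups it is part of the endoscopic classification \cite{Art13}.

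Our second main result, Theorem \ref{thm:criterion}, reduces the unitarity problem for $G$ to Hecke algebras. Every irreducible representation $V$ contains a representation $\sigma_z$ of a parahoric subgroup that is attached to a \emph{cuspidal datum} (Definition \ref{dfn:datum}). We show that $V$ is unitary if and only if its $\sigma_z$-isotypic subspace is a unitary module over the Hecke algebra of $\sigma_z$. For the trivial representation of an Iwahori subgroup this is the theorem of Barbasch and Moy, which was extended to further cases in \cite{BC13}. The closest earlier work is that of Ciubotaru \cite{Ciu18}, who proved such a criterion for Bushnell--Kutzko types that satisfy a rigidity condition. From these papers, and ultimately from Vogan \cite{Vog84}, we take the idea of studying the signature character. From \cite{Ciu18} we take the idea that one should control the compact part of the cocenter. Our proof differs from theirs in that it uses neither tempered representations nor a deformation of parameters.

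Our third main result, Corollary \ref{cor:char}, says that an invariant distribution which vanishes on the characters of the polystable representations of parahoric subgroups vanishes on every parahoric subgroup. Thus polystable multiplicities determine the Harish-Chandra character there. This is much less explicit than the character formula of \cite[\S4.3]{FKS}, but it holds for all representations of all groups. The unitarity criterion comes from applying the same principle to the negative part of a Hermitian form.

Let us now discuss Theorem \ref{thm:main}. An irreducible representation of a group with an Iwahori decomposition $\bar NMN$ is \emph{split} if it has both $N$-fixed and $\bar N$-fixed vectors. Split representations correspond bijectively to irreducible representations of $M$. This is the induction functor of Dat \cite{Dat09} and Crisp--Meir--Onn \cite{CMO19}. A representation of $G_{x,t}$ is polystable if, at each step of the Moy--Prasad filtration, having $N$-fixed vectors forces it to be split. The definition imitates the description of closed orbits by cocharacters \cite{Kem78}, which also underlies the minimal $K$-types of \cite{MP94}. It mentions neither a twisted Levi subgroup nor a Weil representation. This is why tameness is not needed, and why no sign like that of \cite{FKS} appears.

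The key fact is that the directions at $x$ along which a representation has $N$-fixed vectors form a convex set, provided that the representation is polystable at the deeper levels. As in Serre's theory of complete reducibility \cite{Ser05}, either every direction in this set has an opposite, or the set is contractible. In the first case the representation is polystable. In the second, the Hopf trace formula replaces it by an alternating sum of representations at nearby points, and we continue by a descent in the spirit of \cite{MP94,DeB02}. The applications then follow the pattern of the depth-zero theory \cite{Mor93,MP96}. Our wall-crossing argument adapts that of Howlett and Lehrer \cite{HL94}, and our computation of $\hat V$ is a version of Kato's theorem \cite{Kat93} that needs no presentation of the Hecke algebra.

\section{Notation}\label{sec:notation}

Let $F$ be a non-archimedean local field and let $G$ be the group of $F$-points of a connected reductive $F$-group. Tori, Levi subgroups and parabolic subgroups are defined over $F$, and we identify them with their groups of $F$-points. Representations are smooth and complex. If $H$ is compact and $\tau\in\Irr(H)$, then $e_\tau$ is the projector onto the $\tau$-isotypic part, and $e_H$ is the projector onto the $H$-invariants. We put $\lsup gH=gHg^{-1}$ and $\lsup g\tau(h)=\tau(g^{-1}hg)$. A representation \emph{lies over} an irreducible representation of a subgroup if its restriction contains it. For a parabolic subgroup $P$ and a representation $V$ of $G$, we write $j_P:V\to V_P$ for the projection to the unnormalized Jacquet module.

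Let $\cB$ be the enlarged Bruhat--Tits building of $G$, with a $G$-invariant metric. A maximal split torus $S$ has an apartment $\cA(S)$, which is an affine space under $\fa_S=X_*(S)\otimes\R$. Each $\lambda\in\fa_S$ defines a parabolic subgroup $P_\lambda=M_\lambda N_\lambda$, where $N_\lambda$ is generated by the root groups $X_a$ with $\langle a,\lambda\rangle>0$. If $x\in\cA(S)$, we call $(N_\lambda,M_\lambda,N_{-\lambda})$ a \emph{frame at $x$}. We often write it as $(N,M,\bar N)$, with $P=MN$ and $\bar P=M\bar N$. If moreover $y=x+\lambda$, we call it an \emph{axis from $x$ to $y$}.

For a Levi subgroup $L\supset S$, let $\fa_L\subset\fa_S$ be the subspace on which the roots of $L$ vanish. An element $\mu\in\fa_L$ is \emph{regular} if $M_\mu=L$. The chambers of regular elements correspond to the elements of the set $\cP(L)$ of parabolic subgroups with Levi factor $L$. Let $\cB(L)\subset\cB$ be the union of the apartments of the maximal split tori of $L$. It is stable under translation by $\fa_L$.

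Let $G_{x,r}$ and $G_{x,r+}$, for $r\ge0$, be the Moy--Prasad groups. We abbreviate $K_x=G_{x,0}$ and $U_x=G_{x,0+}$. For a subgroup $H\subset G$ we put $H_{x,r}=H\cap G_{x,r}$ and $H_{x,r+}=H\cap G_{x,r+}$. We use the following standard facts, which need no hypothesis on $G$ or $F$; see \cite[\S\S6.4, 7.4]{BT72}, \cite{MP94,MP96} and \cite[Chapters 7 and 13]{KP23}.
\begin{enumerate}
\item[(B1)] The $G_{x,r}$ are open normal subgroups of the parahoric subgroup $K_x$. They form a neighborhood basis of $1$, and they decrease with $r$, jumping at a discrete set of values. We have $\lsup gG_{x,r}=G_{gx,r}$, and $[U_x,G_{x,r}]\subset G_{x,r+}$ for $r>0$.
\item[(B2)] Let $x\in\cA(S)$ and let $Z$ be the centralizer of $S$. The group $G_{x,r}$ is generated by a subgroup $Z_r\subset Z$, independent of $x$, and the affine root groups $X_\psi$ with $\psi(x)\ge r$. Each $(X_a)_{x,r}$ is generated by those of these $X_\psi$ that lie in $X_a$. For $r>0$ and any positive system, multiplication is a bijection
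\[
\prod_{a<0}(X_a)_{x,r}\times Z_r\times\prod_{a>0}(X_a)_{x,r}\to G_{x,r},
\]
where $a$ runs over the non-divisible roots in any order. Likewise $(N_\lambda)_{x,0}$ is the product of its root subgroups in any order, and it is the full stabilizer of $x$ in $N_\lambda$.
\item[(B3)] Any two facets lie in a common apartment, and $K_x$ is transitive on the apartments containing $x$. The groups $K_x$ and $U_x$ depend only on the facet of $x$ and fix its closure pointwise. The group $U_x$ fixes a neighborhood of $x$. An element of $K_x$ that stabilizes a facet fixes it pointwise. Every parabolic subgroup belongs to some frame at $x$.
\item[(B4)] For $x\in\cB(L)$, the group $L_{x,0}$ is the parahoric subgroup of $L$ at $x$. The groups $L_{x,r}$ satisfy (B1)--(B3) for $L$, and they do not change when $x$ is translated by $\fa_L$.
\end{enumerate}
By (B4), whatever we define or prove for $G$ applies to its Levi subgroups.

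Let $(N,M,\bar N)$ be the frame at $x$ given by $\lambda$, and let $y=x+\epsilon\lambda$ with $\epsilon>0$. By (B2),
\begin{equation}\label{eq:move}
M_{y,r}=M_{x,r},\qquad N_{x,r}\subset N_{y,r+},\qquad \bar N_{y,r}\subset\bar N_{x,r+}.
\end{equation}
For fixed $r\geq0$ and small $\epsilon$ we have
\begin{equation}\label{eq:small}
G_{y,r}=\bar N_{x,r+}M_{x,r}N_{x,r},\qquad G_{y,r+}=\bar N_{x,r+}M_{x,r+}N_{x,r}.
\end{equation}
From now on $\epsilon$ always denotes a sufficiently small positive number.

A point $z\in\cB(L)$ is \emph{$L$-generic} if $N_{z,0}=N_{z,0+}$ for all $LN\in\cP(L)$. In that case $K_z=U_zL_{z,0}$. For example, $x+\epsilon\lambda$ is $M_\lambda$-generic. For $x\in\cB(L)$, the points of $x+\fa_L$ that are not $L$-generic form a locally finite union of hyperplanes, which we call \emph{walls}. The components of the complement are the \emph{alcoves}. Each alcove lies in a facet of $\cB$.

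\section{Statement of Theorem \ref{thm:main}}

Fix a frame $(N,M,\bar N)$. A compact open subgroup $H$ is \emph{decomposed} if $H=(H\cap\bar N)(H\cap M)(H\cap N)$. For a representation $V$ of $H$ we then abbreviate $V^{H\cap N}$ to $V^N$ and $e_{H\cap N}$ to $e_N$. An irreducible representation $\tau$ of $H$ is \emph{split} if $\tau^N\ne0$ and $\tau^{\bar N}\ne0$. The following lemma is essentially contained in \cite[\S2]{Dat09} and \cite[\S2]{CMO19}.

\begin{lem}\label{lem:split}
Let $H$ be decomposed.
\begin{enumerate}
\item If $\tau$ is split, then $\tau^N$ and $\tau^{\bar N}$ are irreducible representations of $H\cap M$, and $e_{\bar N}$ and $e_N$ induce isomorphisms between them. Write $\tau_M$ for their class. Then $\tau\mapsto\tau_M$ is a bijection from the split representations to $\Irr(H\cap M)$. We denote its inverse by $i_H$.
\item For a representation $V$ of $H$ and $\theta\in\Irr(H\cap M)$ we have $(e_{i_H\theta}V)^N=e_Ne_{\bar N}e_\theta V$. If $V^N$ contains a $\theta$-isotypic vector $v$ with $e_{\bar N}v\ne0$, then $V$ contains $i_H\theta$.
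\item Let $H'\subset H$ be decomposed and let $\tau\in\Irr(H)$ be split. Then $\tau$ lies over $i_{H'}\theta'$ whenever $\tau_M$ lies over $\theta'\in\Irr(H'\cap M)$. If $H'\cap P=H\cap P$, then $i_{H'}\tau_M$ occurs once in $\tau$, and no other constituent of $\tau|_{H'}$ has non-zero $N$-invariants.
\item Let $L$ be a Levi subgroup, and suppose that $H$ is decomposed for all frames whose Levi subgroup contains $L$. Whether $\tau$ is split for a frame $(N,L,\bar N)$ does not depend on $N$, and neither does $\tau_L$. We then call $\tau$ \emph{$L$-split}. For $M\supset L$, the representation $\tau$ is $L$-split if and only if it is $M$-split and $\tau_M$ is $L$-split, and then $(\tau_M)_L=\tau_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Y\subset\tau^N$ be irreducible under $H\cap M$. Then $\tau=\C[H\cap\bar N]Y$, so $\tau^{\bar N}=e_{\bar N}Y$ is irreducible. The first sentence follows by symmetry. For $\theta\in\Irr(H\cap M)$, the $\bar N$-invariants of $\Ind_{H\cap P}^H\theta$ are isomorphic to $\theta$. So exactly one constituent of this induced representation has non-zero $\bar N$-invariants. By Frobenius reciprocity it is the unique split $\tau$ with $\tau_M=\theta$.

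(2) Decompose $V$ into irreducible representations and apply (1).

(3) The projector $e_{H\cap\bar N}$ is injective on $\tau^N$, hence so is $e_{H'\cap\bar N}$. The first claim now follows from (2). In the situation of the second claim, $\tau^{H'\cap N}=\tau^N$ is irreducible under $H'\cap M$.

(4) Let $LN\subset MN'$ be parabolic subgroups. Then $\tau^N=(\tau^{N'})^{N\cap M}$, and similarly for $\bar N$. So $\tau$ is split for $(N,L,\bar N)$ if and only if it is split for $(N',M,\bar N')$ and $\tau_M$ is split for $(N\cap M,L,\bar N\cap M)$. This condition, and the resulting representation of $H\cap L$, are unchanged when $N\cap M$ and $\bar N\cap M$ are exchanged. Any two elements of $\cP(L)$ are connected by a sequence of such exchanges.
\end{proof}

By (B2), part (4) applies to $G_{x,t}$ whenever $t>0$ and $x\in\cB(L)$. It also applies to $K_z$ when $z$ is $L$-generic.

\begin{dfn}\label{dfn:polystable}
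Let $x\in\cB$, $t>0$ and $\tau\in\Irr(G_{x,t})$.
\begin{enumerate}
\item $\tau$ is \emph{complemented} if, for every frame $(N,M,\bar N)$ at $x$ with $\tau^N\ne0$, there is $n\in N_{x,0}$ such that $\lsup n\tau$ is $M$-split.
\item $\tau$ is \emph{polystable} if, for every $s\ge t$, the irreducible constituents of $\tau|_{G_{x,s}}$ are complemented.
\item $\tau$ is \emph{cuspidal} if $\tau^N=0$ for every proper parabolic subgroup $MN$. It is \emph{stable} if it is polystable and cuspidal.
\end{enumerate}
Each $G_{x,t+}$ with $t\geq0$ equals $G_{x,t'}$ for some $t'>t$, so these notions apply to it too. An irreducible representation $\sigma$ of $K_x$ is \emph{polystable} if the constituents of $\sigma|_{U_x}$ are polystable. It is \emph{cuspidal} if $\sigma^{N_{x,0}}=0$ for every proper parabolic subgroup $MN$.
\end{dfn}

These notions are invariant under conjugation. By Clifford theory it is enough to test one constituent at each level. The trivial representation of $G_{x,t}$ is polystable, so every representation of $K_x/U_x$ is polystable.

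\begin{dfn}
A \emph{multiplicity function} assigns a complex number $m(H,\kappa)$ to each open subgroup $H$ of a parahoric subgroup and each finite-dimensional representation $\kappa$ of $H$. It is required to be additive in $\kappa$, to be invariant under conjugation by $G$, and to satisfy $m(H',\Ind_H^{H'}\kappa)=m(H,\kappa)$ for $H\subset H'$.
\end{dfn}

The basic example is $\dim\Hom_H(\kappa,V)$ for an admissible representation $V$.

\begin{thm}\label{thm:main}\hfill
\begin{enumerate}
\item Let $x\in\cB(L)$ and $t>0$. An $L$-split $\tau\in\Irr(G_{x,t})$ is polystable if and only if $\tau_L$ is. If $\eta\in\Irr(U_x)$ is polystable and $x\in\cA(S)$, then $\{\lambda\in\fa_S:\eta^{N_\lambda}\ne0\}$ is a convex cone.
\item Let $x,y\in\cB$ and $t\ge0$. Let $\tau\in\Irr(G_{x,t})$ and $\tau'\in\Irr(G_{y,t})$ be polystable, and suppose that both lie over $\rho\in\Irr(G_{x,t}\cap G_{y,t})$. Then there is an axis $(N,M,\bar N)$ from $x$ to $y$ such that
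\[
\rho^{N_{x,t}}\ne0\quad\text{and}\quad\rho^{\bar N_{y,t}}\ne0.
\]
If $t>0$, the axis can be chosen so that moreover $\tau$ and $\tau'$ are $M$-split.
\item Let $m$ be a multiplicity function such that $m(K_x,\sigma)=0$ for all $x\in\cB$ and all polystable $\sigma\in\Irr(K_x)$. Then $m=0$.
\end{enumerate}
\end{thm}

Part (2) plays the role that the intertwining results of \cite[\S4.1]{FKS} play in the tame theory. The proof of the theorem is given in \S\ref{sec:proof} and is independent of \S\ref{sec:appl}.

\numberwithin{equation}{subsection}
\section{Applications of Theorem \ref{thm:main}}\label{sec:appl}

In \S\ref{sub:data} we attach representations of parahoric subgroups to cuspidal data and compute their intertwining. In \S\ref{sub:jacquet} we compare their isotypic spaces with Jacquet modules. The unitarity criterion is proved in \S\ref{sub:criterion}, and it is applied to the Aubert involution in \S\ref{sub:aubert}.

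\subsection{Cuspidal data and their intertwining}\label{sub:data}

\begin{dfn}\label{dfn:datum}
A \emph{cuspidal datum} is a triple $\fd=(L,A,\sigma_L)$. Here $L$ is a Levi subgroup, $A=x+\fa_L$ for some $x\in\cB(L)$, and $\sigma_L$ is a polystable cuspidal irreducible representation of $L_0:=L_{x,0}$, taken up to isomorphism. For an $L$-generic point $z\in A$ we put
\[
\sigma_z=i_{K_z}\sigma_L\in\Irr(K_z),\qquad e_z=e_{\sigma_z}.
\]
\end{dfn}

When a datum is fixed we say \emph{generic} instead of $L$-generic. The pair $(K_z,\sigma_z)$ depends only on the alcove of $z$. By Lemma \ref{lem:split}(3) and Theorem \ref{thm:main}(1), one constituent of $\sigma_z|_{U_z}$ is $L$-split and polystable. Since $K_z=U_zL_0$, all of them are. The same equality and (B3) show that every apartment through $z$ is $U_z$-conjugate to an apartment in $\cB(L)$.

\begin{lem}\label{lem:descent}
Let $\sigma\in\Irr(K_x)$ be polystable. Let $(N,M,\bar N)$ be the frame at $x$ given by $\lambda$, and suppose that $\sigma^{N_{x,0}}\ne0$. Put $y=x+\epsilon\lambda$. Then $\sigma|_{U_x}$ has an $M$-split constituent $\eta$ such that $\sigma$ lies over $i_{U_y}\eta_M$.
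\end{lem}

\begin{proof}
Let $v\ne0$ be fixed by $N_{x,0}$, and choose $\eta\in\Irr(U_x)$ with $e_\eta v\ne0$. Then $\eta^N\ne0$, so $\lsup n\eta$ is $M$-split for some $n\in N_{x,0}$. Since $e_{\lsup n\eta}v=ne_\eta v\ne0$, we may assume that $\eta$ is $M$-split. The vector $v'=e_{\eta_M}v$ is fixed by $N_{x,0}$. It is not killed by $e_{\bar N_{x,0+}}$, because $e_\eta v'=e_\eta v$ is not. Now apply Lemma \ref{lem:split}(2) to $U_y=\bar N_{x,0+}M_{x,0+}N_{x,0}$.
\end{proof}

\begin{lem}\label{lem:support}
Every polystable $\sigma\in\Irr(K_x)$ lies over $\sigma_z$ for some cuspidal datum and some generic $z$ with $K_z\subset K_x$.
\end{lem}

\begin{proof}
Choose a frame $(N,L,\bar N)$ at $x$, given by $\lambda$, such that $LN$ is minimal subject to $\sigma^{N_{x,0}}\ne0$. The point $z=x+\epsilon\lambda$ is $L$-generic. Let $\sigma'$ be a constituent of $\sigma|_{K_z}$ that lies over the representation $i_{U_z}\eta_L$ of Lemma \ref{lem:descent}. The groups $K_z$ and $U_z$ have the same intersections with $N$ and with $\bar N$. So $\sigma'$ is $L$-split and $\sigma'_L$ lies over $\eta_L$. Hence $\sigma'_L$ is polystable, by Theorem \ref{thm:main}(1). It is cuspidal by the minimality of $LN$, since $N_{z,0}=N_{x,0}$ and $L_{z,0}=L_{x,0}$.
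\end{proof}

\begin{lem}\label{lem:flat}
Fix a cuspidal datum and a generic $z\in A$. Let $S\subset L$ satisfy $z\in\cA(S)$, and let $\lambda\in\fa_S$. If $\sigma_z^{N_\lambda}\ne0$, then $\lambda\in\fa_L$. Consequently, if a parabolic subgroup $Q$ has unipotent radical $N_Q$ and $\sigma_z^{N_Q\cap K_z}\ne0$, then $Q$ is $U_z$-conjugate to a parabolic subgroup containing $L$.
\end{lem}

\begin{proof}
Let $y=z+\epsilon\lambda$ and let $\eta$ be as in Lemma \ref{lem:descent}. Then $\eta$ is both $M_\lambda$-split and $L$-split. Let $\mu\in\fa_L$ be regular, and put $\nu=\mu+\delta\lambda$ for a small $\delta>0$. By the convexity in Theorem \ref{thm:main}(1), $\eta$ has non-zero invariants under $N_\nu$ and under $N_{-\nu}$. So it is split for $M_\nu=L\cap M_\lambda$.

By Lemma \ref{lem:split}(4), $i_{U_y}\eta_{M_\lambda}$ is also $M_\nu$-split. Hence $\sigma_z$ has a non-zero vector fixed by $U_y\cap N_\nu$. This group contains $N_\mu\cap K_z=N_\mu\cap U_z$ and $N_\lambda\cap L_0$. So $\sigma_L=\sigma_z^{N_\mu}$ has non-zero invariants under $N_\lambda\cap L_0$. Since $\sigma_L$ is cuspidal, $N_\lambda\cap L=1$, that is, $\lambda\in\fa_L$. For the last claim, conjugate a frame at $z$ containing $Q$ into $\cB(L)$ by an element of $U_z$.
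\end{proof}

\begin{pro}\label{pro:bruhat}
Let $\fd=(L,A,\sigma_L)$ and $\fd'=(L',A',\sigma'_{L'})$ be cuspidal data, and let $z\in A$ and $z'\in A'$ be generic. Suppose that $\sigma_z$ and $\sigma'_{z'}$ have a common constituent on $K_z\cap K_{z'}$. Then there are $u\in U_z$ and $u'\in U_{z'}$ such that $uu'$ carries $\fd'$ to $\fd$.
\end{pro}

\begin{proof}
Let $\rho$ be a common constituent. Let $(N,M,\bar N)$ be the axis provided by Theorem \ref{thm:main}(2), given by $\lambda=z'-z\in\fa_S$. Replace $\fd$ by a $U_z$-conjugate and $\fd'$ by a $U_{z'}$-conjugate so that $S\subset L$ and $S\subset L'$. This does not change $\sigma_z$ or $\sigma'_{z'}$, and we claim that now $\fd=\fd'$.

By Lemma \ref{lem:flat}, $\lambda\in\fa_L\cap\fa_{L'}$. So $M$ contains $L$ and $L'$, and both $\sigma_z$ and $\sigma'_{z'}$ are $M$-split. The group $J=K_z\cap K_{z'}$ is decomposed. By \eqref{eq:move} it satisfies $J\cap P=K_z\cap P$ and $J\cap\bar P=K_{z'}\cap\bar P$. Lemma \ref{lem:split}(3) gives $\rho\cong i_J((\sigma_z)_M)$ and $\rho\cong i_J((\sigma'_{z'})_M)$. Hence $(\sigma_z)_M\cong(\sigma'_{z'})_M$.

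Let $\mu'\in\fa_{L'}$ be regular. Then $(\sigma_z)_M$ has non-zero invariants under $N_{\mu'}\cap M$. So $\sigma_z$ has non-zero invariants under $N_{\lambda+\delta\mu'}$ for small $\delta>0$, and Lemma \ref{lem:flat} gives $\mu'\in\fa_L$. Thus $\fa_{L'}\subset\fa_L$, and by symmetry $L=L'$. Then $A=A'$, because both contain $z'$. Finally $\sigma_L\cong\sigma'_L$ by Lemma \ref{lem:split}(4).
\end{proof}

\subsection{Jacquet modules}\label{sub:jacquet}

Fix a cuspidal datum $\fd=(L,A,\sigma_L)$ and $P=LN\in\cP(L)$. For generic $z\in A$ we write $N(z)=N_{z,0}$ and $\bar N(z)=\bar N_{z,0}$. For a representation $V$ of $G$ we put
\begin{equation}\label{eq:Y}
Y_z=(e_zV)^{N(z)}=e_{N(z)}e_{\bar N(z)}e_{\sigma_L}V.
\end{equation}

\begin{pro}\label{pro:jacquet}
Let $V$ be admissible.
\begin{enumerate}
\item If $z,z'\in A$ are generic and $z'-z$ lies in the closure of the chamber of $P$, then $e_{N(z')}$ induces a bijection $Y_z\to Y_{z'}$.
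\item The map $j_P$ induces a bijection $Y_z\to e_{\sigma_L}V_P$, and hence a bijection
\[
\Hom_{K_z}(\sigma_z,V)\to\Hom_{L_0}(\sigma_L,V_P).
\]
\end{enumerate}
\end{pro}

\begin{proof}
(1) We have $N(z)\subset N(z')$ and $\bar N(z')\subset\bar N(z)$, so $e_{N(z')}Y_z\subset Y_{z'}$ by \eqref{eq:Y}. It is enough to prove injectivity. Indeed, $\dim Y_z$ does not depend on $P$, so injectivity for $\bar P$ gives the reverse inequality of dimensions.

Move $z'$ within its alcove so that $z'-z$ lies in the open chamber and the segment $[z,z']$ meets the walls one at a time. This reduces us to two adjacent alcoves. Choose points $z_-$ and $z_+$ in them that are mirror images in the separating wall, labelled so that $N(z_-)\subset N(z_+)$ and $\bar N(z_+)\subset\bar N(z_-)$. The kernel of $e_{N(z_+)}$ on $Y_{z_-}$ is stable under $L_0$. So it equals $W^{N(z_-)}$ for some $K_{z_-}$-submodule $W\subset e_{z_-}V$. We must show that it is zero.

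We first claim that $e_{z_+}W=0$. Put $\bar Y=W^{\bar N(z_-)}$. Then $e_{N(z_+)}\bar Y=e_{N(z_+)}e_{N(z_-)}\bar Y=0$. The space $e_{z_+}\bar Y$ lies in $(e_{z_+}V)^{\bar N(z_+)}$, on which $e_{N(z_+)}$ is injective. So $e_{z_+}\bar Y=0$. The claim follows, because $W=\C[N(z_-)]\bar Y$ and $N(z_-)\subset K_{z_+}$.

Next we claim that $e_{z_-}nW=0$ for $n\in N(z_+)\smallsetminus N(z_-)$. Suppose not, and put $y=n^{-1}z_-$, so that $y\ne z_-$. Then $\sigma_{z_-}$ and $\lsup{n^{-1}}\sigma_{z_-}$ have a common constituent on $K_{z_-}\cap K_y$. By Proposition \ref{pro:bruhat} there is $u\in U_{z_-}$ such that $uy$ is a generic point of $A$ and $un^{-1}$ conjugates $e_{z_-}$ to $e_{uy}$. Since $uW=W$, we get $e_{uy}W\ne0$. Both $u$ and $n$ fix pointwise the common face of the two alcoves. So $uy$ and $z_-$ have the same distance to each point of that face, and therefore $uy\in\{z_-,z_+\}$. As $y\ne z_-$, we have $uy=z_+$. This contradicts the first claim.

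Finally let $w\in W^{N(z_-)}$. By the second claim,
\[
0=[N(z_+):N(z_-)]\,e_{z_-}e_{N(z_+)}w=\sum_{n\in N(z_+)/N(z_-)}e_{z_-}nw=w.
\]

(2) Let $z'$ go to infinity along a ray from $z$ in the chamber of $P$. The groups $N(z')$ exhaust $N$, so $j_P$ is injective on $Y_z$ by (1). An element of $e_{\sigma_L}V_P$ has the form $j_P(v)$ with $v\in e_{\sigma_L}V$. The groups $\bar N(z')$ shrink to $1$, so $v$ is fixed by $\bar N(z')$ for distant $z'$. Then $j_P(v)=j_P(e_{N(z')}v)$ lies in $j_P(Y_{z'})$, which equals $j_P(Y_z)$ by (1).
\end{proof}

\subsection{Characters and the unitarity criterion}\label{sub:criterion}

For a finite-dimensional representation $\kappa$ of a compact open subgroup, let $\ch_\kappa$ be its character, extended by zero to $G$.

\begin{cor}\label{cor:char}
Let $\Theta$ be an invariant distribution on $G$ with $\Theta(\overline{\ch_\sigma})=0$ for all polystable representations $\sigma$ of all parahoric subgroups. Then $\Theta$ vanishes on every parahoric subgroup. In particular, the Harish-Chandra character of an admissible representation is determined on parahoric subgroups by the multiplicities of the polystable representations.
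\end{cor}

\begin{proof}
The formula $m(H,\kappa)=\Theta(\overline{\ch_\kappa})/\vol(H)$ defines a multiplicity function. By Theorem \ref{thm:main}(3) it is zero. So $\Theta$ kills the locally constant class functions on $K_x$. By invariance it kills all locally constant functions on $K_x$.
\end{proof}

\begin{pro}\label{pro:positive}
Let $V$ be admissible, and let $h$ be a non-degenerate invariant Hermitian form on $V$. If $h$ is positive definite on $e_\sigma V$ for all polystable representations $\sigma$ of all parahoric subgroups, then $h$ is positive definite.
\end{pro}

\begin{proof}
Let $H$ be a compact open subgroup. Its isotypic subspaces in $V$ are finite-dimensional and mutually orthogonal. So there is an $H$-stable orthogonal decomposition $V=V^+\oplus V^-$ into a positive definite and a negative definite part. The isomorphism class of the representation $V^-$ of $H$ does not depend on the decomposition, because any one choice of $V^-$ projects injectively to any other. A decomposition for $H$ also serves for its open subgroups. Therefore $m(H,\kappa)=\dim\Hom_H(\kappa,V^-)$ is a multiplicity function. It vanishes on polystable representations by hypothesis. By Theorem \ref{thm:main}(3) it is zero, so $V^-=0$.
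\end{proof}

Let $\cH$ be the Hecke algebra of $G$, with the involution $f^*(g)=\overline{f(g^{-1})}$. We regard $e_z$ as a self-adjoint idempotent in $\cH$. A module over $e_z\cH e_z$ is \emph{unitary} if it carries a positive definite Hermitian form $b$ with $b(fw,w')=b(w,f^*w')$.

\begin{thm}\label{thm:criterion}
Let $V$ be an irreducible representation of $G$.
\begin{enumerate}
\item There are a cuspidal datum and a generic point $z$ such that $e_zV\ne0$.
\item For any such datum and point, $V$ is unitary if and only if $e_zV$ is a unitary module over $e_z\cH e_z$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The representation $V$ is admissible. Apply Theorem \ref{thm:main}(3) to $m(H,\kappa)=\dim\Hom_H(\kappa,V)$, and then use Lemma \ref{lem:support}.

(2) If $V$ is unitary, then so is $e_zV$. Conversely, let $b$ be a form that makes $e_zV$ unitary. An irreducible representation not killed by $e_z$ is determined by its $e_z\cH e_z$-module, and passing to this module commutes with taking Hermitian duals. So $V$ carries a non-degenerate invariant sesquilinear form $h$. By Schur's lemma we can scale $h$ so that it restricts to $b$ on $e_zV$, and then $h$ is Hermitian.

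We first show that $h$ is positive definite on $e_{z'}V$ for every generic $z'\in A$. It is enough to pass from a point $z_+$ to a point $z_-$ in an adjacent alcove. Let $z_0$ lie in the common face, so that $K_{z_\pm}\subset K_{z_0}$. Let $V=V^+\oplus V^-$ be a $K_{z_0}$-stable decomposition as in the previous proof. Positivity at $z_+$ means that $e_{z_+}V^-=0$. For a suitable $P$, Proposition \ref{pro:jacquet}(1) shows that $e_{N(z_+)}$ maps $Y_{z_-}\cap V^-$ injectively into $e_{z_+}V^-$. So $Y_{z_-}\cap V^-=0$, and hence $e_{z_-}V^-=0$.

Now let $\sigma\in\Irr(K_x)$ be polystable and occur in $V$. By Lemma \ref{lem:support} it lies over some $\sigma'_{z'}$, attached to a datum $\fd'$. Since $V$ is spanned by the translates of $e_zV$, the representation $\sigma'_{z'}$ shares a constituent with a $G$-conjugate of $\sigma_z$ on the intersection of their groups. By Proposition \ref{pro:bruhat}, after conjugating $(x,\sigma)$ we may assume that $\fd'=\fd$. On $e_\sigma V=\sigma\otimes\Hom_{K_x}(\sigma,V)$, the form $h$ is the product of an inner product on $\sigma$ and a Hermitian form on the second factor. It is positive definite on $e_{z'}\sigma\otimes\Hom_{K_x}(\sigma,V)$, and $e_{z'}\sigma\ne0$. So it is positive definite on $e_\sigma V$. Proposition \ref{pro:positive} completes the proof.
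\end{proof}

\subsection{The Aubert involution}\label{sub:aubert}

We recall the definition. The \emph{corank} of a parabolic subgroup with Levi factor $M$ is $\dim\fa_M/\fa_G$. Let $V$ be irreducible. Let $E^k$ be the direct sum of the unnormalized inductions $\Ind_Q^GV_Q$ over the standard parabolic subgroups $Q$ of corank $k$. We regard an element of $E^k$ as a function $s$ on the set of all parabolic subgroups of corank $k$, with $s(Q)\in V_Q$, that is locally of the form $Q\mapsto j_Q(v)$ with $v\in V$. The differential $\partial:E^{k-1}\to E^k$ is given by
\[
(\partial s)(P)=\sum_{Q\supset P}[P:Q]\,j_P(s(Q)).
\]
Here $Q$ has corank $k-1$, and $[P:Q]=\pm1$ is the incidence number in the Tits building, whose simplices are oriented by an ordering of the types of vertices.

Let $d$ be the largest $k$ with $E^k\ne0$. The complex $E^\bullet$ is exact except in degree $d$, and
\[
\hat V=E^d/\partial E^{d-1}
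\]
is irreducible. The map $V\mapsto\hat V$ is an involution on the set of isomorphism classes of irreducible representations. For these facts see \cite[Th\'eor\`eme 3.6 and Corollaire 3.9]{Aub95} with its erratum, and also \cite{SS97,BBK18}.

\begin{thm}\label{thm:aubert}
An irreducible representation $V$ of $G$ is unitary if and only if $\hat V$ is unitary.
\end{thm}

Fix a cuspidal datum $\fd=(L,A,\sigma_L)$ as in Theorem \ref{thm:criterion}(1). By Proposition \ref{pro:jacquet}, $e_zV\ne0$ for all generic $z\in A$, and $V_P\ne0$ for $P\in\cP(L)$. If $V_Q\ne0$, then $j_{Q'}(e_zV)\ne0$ for some conjugate $Q'$ of $Q$. By Lemma \ref{lem:flat}, $Q$ then contains a conjugate of $L$. Hence $d=\dim\fa_L/\fa_G$. If $d=0$ then $\hat V=V$, so we assume that $d\ge1$.

The proper parabolic subgroups containing $L$ are the simplices of a triangulated sphere of dimension $d-1$ in the Tits building. Fix an orientation of this sphere. For $P\in\cP(L)$, let $o(P)=\pm1$ compare it with the orientation of the simplex $P$.

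Let $Q\supset L$ be a parabolic subgroup, let $z\in A$ be generic, and let $v\in e_zV$. We write $s_{z,Q}(v)$ for the function that equals $j_{Q'}(v)$ at each $Q'$ in the $K_z$-orbit of $Q$ and vanishes elsewhere. This orbit is open and closed, so $s_{z,Q}(v)\in E^\bullet$. The map $s_{z,Q}$ is $K_z$-equivariant.

\begin{lem}\label{lem:beta}
For $P\in\cP(L)$ and $v\in e_zV$, the class $\beta_z(v)\in\hat V$ of $o(P)s_{z,P}(v)$ is independent of $P$. The map $\beta_z:e_zV\to e_z\hat V$ is a $K_z$-isomorphism.
\end{lem}

\begin{proof}
Distinct parabolic subgroups containing $L$ are not $K_z$-conjugate. Indeed, let $Q=MN'$ with $M\supset L$. A $K_z$-conjugate of $Q$ has the form $\lsup{\bar n}Q$ with $\bar n\in\bar N'$. If it contains $L$, then $\bar n$ commutes with the split center of $L$, so $\bar n=1$.

By the Mackey formula, $\Hom_{K_z}(\sigma_z,E^k)$ is the direct sum of the spaces $\Hom_{K_z\cap Q}(\sigma_z,V_Q)$ over the $K_z$-orbits of parabolic subgroups $Q$ of corank $k$. By Lemma \ref{lem:flat}, only the orbits of those $Q$ that contain $L$ contribute. For such a $Q$, choose $P\in\cP(L)$ inside $Q$ and consider the maps
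\[
\Hom_{K_z}(\sigma_z,V)\to\Hom_{M_{z,0}}((\sigma_z)_M,V_Q)\to\Hom_{L_0}(\sigma_L,V_P).
\]
The middle term is $\Hom_{K_z\cap Q}(\sigma_z,V_Q)$. The composite is bijective by Proposition \ref{pro:jacquet}(2). The second map is bijective by the same proposition, applied to $M$ and the admissible representation $V_Q$. So the first map is bijective. This shows that each $s_{z,Q}$ is injective and that
\[
e_zE^k=\bigoplus_Qs_{z,Q}(e_zV),
\]
where $Q$ runs over the parabolic subgroups of corank $k$ containing $L$.

Let $Q\supset L$ have corank $d-1$. Evaluating at the elements of $\cP(L)$ shows that $\partial s_{z,Q}(v)=\sum_P[P:Q]s_{z,P}(v)$, where $P$ runs over the two elements of $\cP(L)$ contained in $Q$. Thus $e_z\hat V$ is the tensor product of $e_zV$ with the top reduced cohomology of the sphere, and the lemma follows.
\end{proof}

We next compare the maps $\beta_z$ for different $z$. Let $z,z'\in A$ be generic, and choose $P=LN\in\cP(L)$ so that $z-z'$ lies in the closure of its chamber. Put
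\[
J=K_z\cap K_{z'}=\bar N(z)L_0N(z'),\qquad\rho=i_J\sigma_L.
\]
By Lemma \ref{lem:split}(3), $\rho$ occurs once in $\sigma_z$ and once in $\sigma_{z'}$. It is their only common constituent. Indeed, $\sigma_z=\C[\bar N(z)]\sigma_z^{N(z)}$, so every constituent of $\sigma_z|_J$ has non-zero $N(z')$-invariants, and $\rho$ is the only constituent of $\sigma_{z'}|_J$ with this property. We put
\[
c_z=\dim\sigma_z/\vol(K_z),\qquad c_\rho=\dim\rho/\vol(J).
\]

\begin{lem}\label{lem:inverse}
For $v'\in e_\rho e_{z'}V$ we have $e_{z'}\beta_z(e_zv')=(c_{z'}/c_\rho)\,\beta_{z'}(v')$.
\end{lem}

\begin{proof}
We first show that $j_P(e_zv')=j_P(v')$ for all $v'\in e_{z'}V$. Both sides are unchanged when $v'$ is translated by $N(z')$, so we may assume that $v'$ is fixed by $\bar N(z')$. Then $v'$ is $\sigma_L$-isotypic and fixed by $\bar N(z)$. By \eqref{eq:Y} we get $e_{N(z)}v'\in e_zV$. So $e_{N(z)}v'=e_{N(z)}e_zv'$, and we apply $j_P$.

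By $J$-equivariance, the same identity holds for every parabolic subgroup in the $J$-orbit of $P$, which is also its $K_z$-orbit. The $K_{z'}$-orbit of $P$ is the disjoint union of the translates of this orbit by $K_{z'}/J=\bar N(z')/\bar N(z)$. Hence
\[
\sum_{k\in K_{z'}/J}k\,s_{z,P}(e_zk^{-1}v')=s_{z',P}(v').
\]
Let $\Phi$ be the $J$-endomorphism $\beta_{z'}^{-1}e_{z'}\beta_ze_z$ of $e_{z'}V$. The last formula gives $\sum_kk\Phi k^{-1}=1$. The map $\Phi$ kills all $J$-isotypic subspaces other than that of $\rho$. So, on $e_{z'}V=\sigma_{z'}\otimes\Hom_{K_{z'}}(\sigma_{z'},V)$, it has the form $e_\rho\otimes T$. By Schur's lemma, $\sum_kke_\rho k^{-1}$ acts on $\sigma_{z'}$ by the scalar $[K_{z'}:J]\dim\rho/\dim\sigma_{z'}=c_\rho/c_{z'}$. Therefore $T=c_{z'}/c_\rho$.
\end{proof}

The lemma also holds with $z$ and $z'$ exchanged, as one sees by using $\bar P$. It says that the operators $e_{z'}e_z$ on $\hat V$ are, up to positive factors, inverse to the operators $e_ze_{z'}$ on $V$. This is the form that the Iwahori--Matsumoto involution takes here.

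\begin{proof}[Proof of Theorem \ref{thm:aubert}]
Since $V\mapsto\hat V$ is an involution, it is enough to show that $\hat V$ is unitary when $V$ is. Let $\langle\ ,\ \rangle$ be an invariant inner product on $V$. For generic $z\in A$, define a $K_z$-invariant inner product on $e_z\hat V$ by
\[
b_z(\beta_zv_1,\beta_zv_2)=c_z^{-1}\langle v_1,v_2\rangle.
\]
We claim that
\begin{equation}\label{eq:adjoint}
b_{z'}(e_{z'}w,w')=b_z(w,e_zw')\qquad(w\in e_z\hat V,\ w'\in e_{z'}\hat V).
\end{equation}
Both sides are $J$-invariant, so we may assume that $w$ and $w'$ are $\rho$-isotypic. By Lemma \ref{lem:inverse}, the maps $e_z:e_\rho e_{z'}V\to e_\rho e_zV$ and $e_{z'}:e_\rho e_zV\to e_\rho e_{z'}V$ are injective, hence bijective. So we can write $w=\beta_z(e_zv')$ and $w'=\beta_{z'}(e_{z'}v)$ with $v'\in e_\rho e_{z'}V$ and $v\in e_\rho e_zV$. Lemma \ref{lem:inverse} then gives
\[
b_{z'}(e_{z'}w,w')=c_\rho^{-1}\langle v',e_{z'}v\rangle=c_\rho^{-1}\langle v',v\rangle=c_\rho^{-1}\langle e_zv',v\rangle=b_z(w,e_zw').
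\]
This proves \eqref{eq:adjoint}.

Let $\cN$ be the stabilizer of $\fd$ in $G$. For $n\in\cN$ we have $n\,s_{z,P}(v)=s_{nz,\lsup nP}(nv)$. So $n\beta_z(v)=\pm\beta_{nz}(nv)$, with a sign that does not depend on $v$. Since $c_{nz}=c_z$, the element $n$ is an isometry from $b_z$ to $b_{nz}$.

We now show that
\begin{equation}\label{eq:star}
b_z(e_zgw,w')=b_z(w,e_zg^{-1}w')\qquad(g\in G,\ w,w'\in e_z\hat V).
\end{equation}
If $\sigma_z$ and $\lsup g\sigma_z$ have no common constituent on $K_z\cap K_{gz}$, then both sides vanish. Otherwise $g\in U_z\cN U_z$, by Proposition \ref{pro:bruhat}. Since $b_z$ is $K_z$-invariant, we may assume that $g=n\in\cN$. Then \eqref{eq:adjoint} gives
\[
b_z(e_znw,w')=b_{nz}(nw,e_{nz}w')=b_z(w,n^{-1}e_{nz}w')=b_z(w,e_zn^{-1}w').
\]
This proves \eqref{eq:star}. Hence $e_z\hat V$ is a non-zero unitary module over $e_z\cH e_z$. By Theorem \ref{thm:criterion}(2), $\hat V$ is unitary.
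\end{proof}

\begin{cor}
The Aubert dual of an irreducible tempered representation is unitary. \qed
\end{cor}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In \S\ref{sub:dir} we attach a set of directions to each representation of a Moy--Prasad group. Its convexity, proved in \S\ref{sub:convex}, yields part (1) of the theorem. Parts (2) and (3) are proved in \S\ref{sub:int} and \S\ref{sub:mult}.

\subsection{Directions}\label{sub:dir}

Fix $x\in\cB$. A \emph{direction} at $x$ is the germ at $s=0$ of a path $s\mapsto x+s\lambda$, for $s\ge0$, in an apartment $\cA(S)\ni x$. Let $T_x$ be the set of directions. It is the union of the spaces $\fa_S$, which we call its apartments. By (B3), any two directions lie in a common apartment. Their sum and their inner product do not depend on this apartment, because both can be expressed through midpoints and distances in $\cB$. Two directions are \emph{opposite} if their sum is zero.

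The group $K_x$ acts on $T_x$, and $U_x$ acts trivially. In particular $T_x$ has only finitely many apartments. The group $(X_a)_{x,0}$ fixes each $\lambda\in\fa_S$ with $\langle a,\lambda\rangle\ge0$. The stabilizer of $\lambda$ in $K_x$ is
\begin{equation}\label{eq:stab}
K_{x+\epsilon\lambda}=U_x\,(N_\lambda)_{x,0}\,(M_\lambda)_{x,0}.
\end{equation}
By (B3), this group is transitive on the apartments of $\cB$ that contain the germ $\lambda$. There are two consequences. First, the parabolic subgroups $P_\lambda$ attached to the various representatives of a direction form one $U_x$-orbit. Second, the group \eqref{eq:stab} fixes pointwise the closure of the facet of $\lambda$ for the root hyperplanes in $\fa_S$, so these facets form a well-defined finite partition of $T_x$.

Let $t>0$ and $\tau\in\Irr(G_{x,t})$. We define
\[
D(\tau)=\{\lambda\in T_x:\ \text{some $U_x$-conjugate of $\tau$ has non-zero $N_\lambda$-invariants}\}.
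\]
This does not depend on the representatives chosen for the directions. It is a union of closed facets, and $D(\lsup g\tau)=gD(\tau)$ for $g\in K_x$. If $\tau$ lies over $\eta\in\Irr(G_{x,t+})$, then $D(\tau)\subset D(\eta)$. If $\tau$ is $L$-split, then $\fa_L\subset D(\tau)$.

\begin{lem}\label{lem:conj}
Let $(N,M,\bar N)$ be the frame at $x$ given by $\lambda$.
\begin{enumerate}
\item For $n\in N_{x,0}$, the representations $(\lsup n\tau)^N$ and $\tau^N$ of $M_{x,t}$ are isomorphic.
\item If $\tau^N\ne0$ and $-\lambda\in D(\tau)$, then $\lsup n\tau$ is $M$-split for some $n\in N_{x,0+}$.
\item If $\tau$ is $M$-split, $u\in U_x$ and $(\lsup u\tau)^N\ne0$, then $(\lsup u\tau)^N\cong\lsup l\tau_M$ for some $l\in M_{x,0+}$.
\item $\tau$ is complemented if and only if every element of $D(\tau)$ has an opposite in $D(\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The element $n$ normalizes $N_{x,t}$, and $n^{-1}ln\in lN_{x,t}$ for $l\in M_{x,t}$.

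(2) Some $\lsup u\tau$ with $u\in U_x$ has non-zero $\bar N$-invariants. Write $u=\bar pn$ with $\bar p\in\bar P_{x,0+}$ and $n\in N_{x,0+}$. Then $\lsup n\tau$ has non-zero $\bar N$-invariants, and by (1) it has non-zero $N$-invariants.

(3) Write $u=nl\bar n$ with factors in $N_{x,0+}$, $M_{x,0+}$ and $\bar N_{x,0+}$. Then $\lsup{\bar n}\tau$ has non-zero $N$-invariants, and its $\bar N$-invariants are isomorphic to $\tau_M$ by (1). So $\lsup{\bar n}\tau\cong\tau$, by Lemma \ref{lem:split}(1). Now apply (1) to $\lsup{nl}\tau$.

(4) Let $\tau$ be complemented and $\lambda\in D(\tau)$. After conjugating by $U_x$ we may assume that $\tau^N\ne0$. If $\lsup n\tau$ is $M$-split with $n\in N_{x,0}$, then $n^{-1}(-\lambda)$ lies in $D(\tau)$ and is opposite to $\lambda$. Conversely, suppose that $\tau^N\ne0$ and that $\lambda$ has an opposite in $D(\tau)$. By the transitivity of \eqref{eq:stab}, this opposite is $n(-\lambda)$ for some $n\in N_{x,0}$. Then (2) applies to $\lsup{n^{-1}}\tau$.
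\end{proof}

\subsection{Convexity}\label{sub:convex}

The next lemma is the only place where we use the commutator relation in (B1) in an essential way.

\begin{lem}\label{lem:convex}
Let $x\in\cB(L)$ and $t>0$. Suppose that $\tau\in\Irr(G_{x,t})$ lies over an $L$-split $\eta\in\Irr(G_{x,t+})$.
\begin{enumerate}
\item The set $D(\tau)\cap\fa_L$ is closed under addition.
\item Let $\lambda\in D(\tau)\cap\fa_L$ and $M=M_\lambda$. Then $\tau$ is $U_x$-conjugate to $\tau_1\otimes\zeta$, where $\tau_1$ is $M$-split, $(\tau_1)_M$ lies over $\eta_M$, and $\zeta$ is a character of $G_{x,t}/G_{x,t+}$ that is trivial on $(P_\lambda)_{x,t}$. If also $-\lambda\in D(\tau)$, we can take $\zeta=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Xi$ be the character group of the abelian group $G_{x,t}/G_{x,t+}$. By (B1), twisting by $\Xi$ commutes with conjugation by $U_x$. By (B2), each $\xi\in\Xi$ is uniquely a product of components, one for $Z$ and one for each non-divisible root. For $\lambda\in\fa_L$ we collect these components according to the sign of the root on $\lambda$, and write $\xi=\xi_{\lambda>0}\,\xi_{\lambda=0}\,\xi_{\lambda<0}$. The component for $Z$ goes into the middle factor.

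Choose an $L$-split $\tau_0\in\Irr(G_{x,t})$ such that $(\tau_0)_L$ lies over $\eta_L$. Then $\tau_0$ lies over $\eta$, by Lemma \ref{lem:split}(3). Let $\Xi_0\subset\Xi$ be the stabilizer of the $U_x$-orbit of $\tau_0$. It is also the stabilizer of the $U_x$-orbit of any twist of $\tau_0$. We claim that, for all $\xi\in\Xi$ and $\lambda\in\fa_L$,
\begin{equation}\label{eq:cone}
\lambda\in D(\tau_0\otimes\xi)\iff\xi_{\lambda>0}\in\Xi_0.
\end{equation}
Let $(N,M,\bar N)$ be the frame given by $\lambda$, and put $\tau_1=\tau_0\otimes\xi_{\lambda=0}$. This representation is $M$-split. If $\xi_{\lambda>0}\in\Xi_0$, then $\tau_0\otimes\xi$ is $U_x$-conjugate to $\tau_1\otimes\xi_{\lambda<0}$, which has non-zero $N$-invariants.

Conversely, suppose that $\lsup u(\tau_0\otimes\xi)$ has non-zero $N$-invariants for some $u\in U_x$. Since $U_x=P_{x,0+}\bar N_{x,0+}$, we may take $u=\bar n\in\bar N_{x,0+}$. The character $\xi_{\lambda<0}$ is trivial on $N_{x,t}$, so $\lsup{\bar n}(\tau_1\otimes\xi_{\lambda>0})$ has non-zero $N$-invariants. The character $\xi_{\lambda>0}$ is trivial on $\bar P_{x,t}$, so by Lemma \ref{lem:conj}(1) the $\bar N$-invariants of this representation are isomorphic to $(\tau_1)_M$. Therefore $\lsup{\bar n}(\tau_1\otimes\xi_{\lambda>0})\cong\tau_1$, and $\xi_{\lambda>0}\in\Xi_0$. This proves \eqref{eq:cone}.

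If $\xi\in\Xi_0$, then $D(\tau_0\otimes\xi)=D(\tau_0)\supset\fa_L$. So \eqref{eq:cone} shows that $\Xi_0$ is stable under all the projections $\xi\mapsto\xi_{\lambda>0}$ with $\lambda\in\fa_L$.

Since $\tau$ and $\tau_0$ both lie over $\eta$, Clifford theory gives $\tau\cong\tau_0\otimes\xi$ for some $\xi\in\Xi$. Let $\lambda,\mu\in D(\tau)\cap\fa_L$. The part of $\xi$ on the roots that are positive on $\lambda$ or on $\mu$ is
\[
\xi'=\xi_{\lambda>0}\cdot\xi_{\mu>0}\cdot\bigl((\xi_{\mu>0})_{\lambda>0}\bigr)^{-1},
\]
and it lies in $\Xi_0$. Hence $\xi_{\lambda+\mu>0}=\xi'_{\lambda+\mu>0}$ lies in $\Xi_0$, which proves (1). For (2) take $\tau_1$ as above and $\zeta=\xi_{\lambda<0}$. If $-\lambda\in D(\tau)$, then $\zeta\in\Xi_0$ by \eqref{eq:cone}.
\end{proof}

\begin{lem}\label{lem:down}
Let $x\in\cB(L)$ and $t>0$. If $\tau\in\Irr(G_{x,t})$ is $L$-split and polystable, then $\tau_L$ is polystable. Every polystable $\tau\in\Irr(G_{x,t})$ is $L_1$-split, with $\tau_{L_1}$ stable, for some Levi subgroup $L_1$ with $x\in\cB(L_1)$.
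\end{lem}

\begin{proof}
By Lemma \ref{lem:split}(3), for the first claim it is enough to show that $\tau_L$ is complemented when $\tau$ is. Fix $LN\in\cP(L)$. Let $(N',M,\bar N')$ be a frame of $L$ at $x$ with $\tau_L^{N'}\ne0$. Then $\tau^{NN'}\ne0$, so $\lsup{nn'}\tau$ is $M$-split for some $n\in N_{x,0}$ and $n'\in N'_{x,0}$. By Lemma \ref{lem:split}(4), the representation $(\lsup{nn'}\tau)^N$ is $M$-split. It is isomorphic to $\lsup{n'}\tau_L$ by Lemma \ref{lem:conj}(1).

For the second claim, choose a minimal parabolic subgroup among those whose unipotent radical has non-zero invariants in $\tau$. As $\tau$ is complemented, it is split for some Levi factor $L_1$ of this parabolic subgroup. The representation $\tau_{L_1}$ is cuspidal by minimality and polystable by the first claim.
\end{proof}

\begin{pro}\label{pro:building}
Let $x\in\cB(L)$ and $t>0$. Let $\tau\in\Irr(G_{x,t})$ be $L$-split, with $\tau_L$ stable.
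\begin{enumerate}
\item For any $v,w\in D(\tau)$ there is $\gamma\in K_x$ with $\lsup\gamma\tau\cong\tau$ and $\gamma v,\gamma w\in\fa_L$.
\item The representation $\tau$ is polystable.
\end{enumerate}
\end{pro}

\begin{proof}
We use induction on the number of distinct groups $G_{x,s}$, $s\ge t$, on which $\tau$ is non-trivial. If $\tau$ is trivial, then $L$ is a minimal Levi subgroup and the claims follow from (B3). Otherwise we may assume that $G_{x,t}\ne G_{x,t+}$.

Let $\theta$ be a constituent of $\tau_L$ on $L_{x,t+}$. Then $\tau$ lies over $\eta=i_{G_{x,t+}}\theta$. By Lemma \ref{lem:down} for $L$, the representation $\eta$ is $L_1$-split with $\eta_{L_1}$ stable, for some $L_1\subset L$. By induction $\eta$ is polystable. Also by induction, any two elements of $D(\tau)\subset D(\eta)$ lie in $\fa_{L'}$ for some $K_x$-conjugate $L'$ of $L_1$ such that $\eta$ is $L'$-split. Lemma \ref{lem:convex}(1) now shows that $D(\tau)$ is closed under addition.

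Let $\mu\in\fa_L$ be regular and let $w\in D(\tau)$. We shall find $\gamma\in K_x$ that fixes $\tau$, fixes the closed chamber of $\mu$ in $\fa_L$ pointwise, and satisfies $\gamma w\in\fa_L$. This implies (1): first move $v$ into $\fa_L$, then choose $\mu$ so that its closed chamber contains the image of $v$, and move the image of $w$.

Choose an apartment of $T_x$ that contains $\mu$ and $w$. By the transitivity of \eqref{eq:stab}, it has the form $n\fa_S$ with $n\in(N_\mu)_{x,0}$ and $S\subset L$. Write $w=n\lambda$ with $\lambda\in\fa_S$. For small $\delta>0$ the element $n$ fixes $\mu+\delta\lambda$, so
\[
\mu+\delta\lambda=n(\mu+\delta\lambda)=\mu+\delta w\in D(\tau).
\]
Thus a $U_x$-conjugate of $\tau$ has non-zero invariants under $N_{\mu+\delta\lambda}=N_\mu(N_\lambda\cap L)$. By Lemma \ref{lem:conj}(3), a conjugate of $\tau_L$ has non-zero invariants under $N_\lambda\cap L$. Since $\tau_L$ is cuspidal, $\lambda\in\fa_L$.

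The root groups with $\langle a,\lambda\rangle\ge0$ fix $\lambda$. So by (B2) we may replace $n$ by an element of $(N_\mu\cap N_{-\lambda})_{x,0}$ without changing $n\lambda$. The representation $\tau$ is $M_\lambda$-split. By Lemma \ref{lem:conj}(1), the $N_{-\lambda}$-invariants of $\lsup{n^{-1}}\tau$ are isomorphic to $\tau_{M_\lambda}$. Moreover $\lambda\in D(\lsup{n^{-1}}\tau)$. Apply Lemma \ref{lem:conj}(1) and (2) to the frame given by $-\lambda$. We obtain $u\in U_x$ such that $\lsup{un^{-1}}\tau$ is $M_\lambda$-split and corresponds to $\tau_{M_\lambda}$, hence is isomorphic to $\tau$. The element $\gamma=un^{-1}$ has the required properties.

By (1), every element of $D(\tau)$ has an opposite in $D(\tau)$. So $\tau$ is complemented, by Lemma \ref{lem:conj}(4). Since $\eta$ is polystable, so is $\tau$.
\end{proof}

\begin{rem}\label{rem:convex}
Let $\tau\in\Irr(G_{x,t})$ lie over a polystable representation of $G_{x,t+}$. Then $D(\tau)$ is closed under addition, whether or not $\tau$ is complemented. This follows from Lemma \ref{lem:down}, Proposition \ref{pro:building}(1) and Lemma \ref{lem:convex}(1), as in the proof above.
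\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
If $\tau$ is polystable, then so is $\tau_L$, by Lemma \ref{lem:down}. Conversely, let $\tau_L$ be polystable. By Lemma \ref{lem:down} for $L$, the representation $\tau$ is $L_1$-split with $\tau_{L_1}$ stable, for some $L_1\subset L$. So $\tau$ is polystable by Proposition \ref{pro:building}(2).

A representation $\eta$ of $U_x$ is isomorphic to its $U_x$-conjugates. So the cone in the last assertion is $D(\eta)\cap\fa_S$, and it is convex by Remark \ref{rem:convex}.
\end{proof}

\subsection{Intertwining}\label{sub:int}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Fix $t_0>0$ such that $\tau$ is trivial on $G_{x,t_0}$ and $\tau'$ is trivial on $G_{y,t_0}$. Only finitely many distinct pairs $(G_{x,s},G_{y,s})$ occur for $0\le s\le t_0$, and we use descending induction on them. For trivial representations any axis will do. So we may assume that the statement holds at level $t+$, which is a positive level. Put
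\begin{align*}
J&=G_{x,t}\cap G_{y,t},&J_+&=G_{x,t+}\cap G_{y,t+},\\
J_1&=G_{x,t}\cap G_{y,t+},&J_2&=G_{x,t+}\cap G_{y,t}.
\end{align*}
Choose a constituent $\rho_+$ of $\rho|_{J_+}$. For $i=1,2$, choose a constituent $\rho_i$ of $\rho|_{J_i}$ that lies over $\rho_+$. Choose a constituent $\eta'$ of $\tau'|_{G_{y,t+}}$ that lies over $\rho_1$, and a constituent $\eta$ of $\tau|_{G_{x,t+}}$ that lies over $\rho_2$.

By induction there is an axis $(N,M,\bar N)$ for which $\eta$ and $\eta'$ are split and $\rho_+$ has non-zero invariants under $N_{x,t+}$ and under $\bar N_{y,t+}$. By \eqref{eq:move},
\[
J_1=\bar N_{y,t+}M_{y,t+}N_{x,t}.
\]
So $J_1$ is decomposed and $J_1\cap\bar P=G_{y,t+}\cap\bar P$. The constituent $\rho_1$ of $\eta'|_{J_1}$ has non-zero $\bar N$-invariants, so it is split by Lemma \ref{lem:split}(3). Therefore $\rho$ has non-zero $N_{x,t}$-invariants. The same argument with $\rho_2$ and $\eta$ shows that it has non-zero $\bar N_{y,t}$-invariants. This finishes the proof when $t=0$.

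Let $t>0$. For every axis the group $J$ is decomposed, with $J\cap P=G_{x,t}\cap P$ and $J\cap\bar P=G_{y,t}\cap\bar P$. The groups $N_{x,0}$ and $\bar N_{y,0}$ fix both $x$ and $y$, so conjugation by them takes axes to axes.

We know that $\tau^N\ne0$. Since $\tau$ is complemented, we can conjugate the axis by an element of $N_{x,0}$ so that $\tau$ becomes split. This does not change $N$. By Lemma \ref{lem:split}(3), $\rho$ is split for the new axis. Hence $\tau'$ has non-zero invariants under the new $\bar N$.

Since $\tau'$ is complemented, we can now conjugate the axis by an element of $\bar N_{y,0}$ so that $\tau'$ becomes split. This does not change $\bar N$. By Lemma \ref{lem:split}(3) again, $\rho$ is split for this last axis. So $\tau$, which lies over $\rho$, has non-zero $N$-invariants for it. It also still has non-zero $\bar N$-invariants. Thus $\tau$, $\tau'$ and $\rho$ are all split.
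\end{proof}

\subsection{Multiplicity functions}\label{sub:mult}

Let $m$ be a non-zero multiplicity function. We must find a polystable representation of a parahoric subgroup on which $m$ does not vanish.

Let $H$ be an open normal subgroup of $K_x$ and let $\tau\in\Irr(H)$. We say that $m$ \emph{meets} $(x,\tau)$ if $m(K_x,\sigma)\ne0$ for some $\sigma\in\Irr(K_x)$ lying over $\tau$. Inducing to $K_x$ gives the following criterion.
\begin{enumerate}
\item[$(*)$] Let $H\subset\Gamma\subset K_x$, and let $\kappa$ be a representation of $\Gamma$ with $m(\Gamma,\kappa)\ne0$. If all constituents of $\kappa|_H$ are $K_x$-conjugate to $\tau$, then $m$ meets $(x,\tau)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
\emph{Step 1: an extremal choice.} Call a quadruple $(L,x,t,\theta)$ \emph{relevant} if $x\in\cB(L)$, $t\ge0$, $\theta\in\Irr(L_{x,t+})$ is stable, and $m$ meets $(x,i_{G_{x,t+}}\theta)$. Relevant quadruples exist: take $L$ minimal, $t$ large and $\theta$ trivial. Choose a relevant quadruple $(L,x_0,t_0,\theta_0)$ with $\dim L$ maximal, and put $A=x_0+\fa_L$.

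For $0\le t\le t_0$, every $\theta\in\Irr(L_{x_0,t+})$ lying over $\theta_0$ is stable, because its constituents at the intermediate levels are cuspidal and hence complemented. Let $\Omega$ be the set of $(y,t)\in A\times[0,t_0]$ such that $m$ meets $(y,i_{G_{y,t+}}\theta)$ for some such $\theta$.

The set $\Omega$ is closed. Indeed, let $(y',t')\in\Omega$ be sufficiently near a given $(y,t)\in A\times[0,t_0]$, with corresponding representation $\theta'$. Then $K_{y'}\subset K_y$ and $G_{y,t+}\subset G_{y',t'+}$. Choose a constituent $\theta$ of $\theta'$ on $L_{x_0,t+}$ that lies over $\theta_0$. By Lemma \ref{lem:split}(3), $i_{G_{y',t'+}}\theta'$ lies over $i_{G_{y,t+}}\theta$. Since $G_{y,t+}$ is normal in $K_{y'}$, the criterion $(*)$ applies with $\Gamma=K_{y'}$ and gives $(y,t)\in\Omega$.

The set $\Omega$ is also stable under the split center of $L$, which acts cocompactly on $A$. So $t$ attains its minimum on $\Omega$. If this minimum is $0$, then we are done by Theorem \ref{thm:main}(1). We therefore assume that the minimum $t$ is positive, and we shall derive a contradiction.

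Fix a representation $\theta$ that realizes the minimum. For $y\in A$ put $\eta_y=i_{G_{y,t+}}\theta$. Each $\eta_y$ is polystable, and Proposition \ref{pro:building} applies to it. Consider the triples $(y,M,\tau)$ with the following properties: $M\supset L$ is a Levi subgroup; $y\in A$ is $M$-generic; $\tau\in\Irr(G_{y,t})$ is $M$-split and lies over $\eta_y$; and $m$ meets $(y,\tau)$. There is such a triple with $M=G$. Choose one with $\dim M$ minimal.

\medskip
\emph{Step 2: $\tau$ is complemented.} Suppose not. By Remark \ref{rem:convex}, $D(\tau)$ is closed under addition. It contains $\fa_M$. Since $K_y=U_yM_{y,0}$, the subspace $\fa_M$ is fixed pointwise by $K_y$ and lies in every apartment of $T_y$. So $D(\tau)$ is stable under translation by $\fa_M$.

Let $D'$ be the set of unit vectors in $D(\tau)$ that are orthogonal to $\fa_M$. Its non-empty intersections with the facets of $T_y$ are the cells of a finite regular cell complex. By Lemma \ref{lem:conj}(4), some element of $D(\tau)$ has no opposite in $D(\tau)$. Translating it by $\fa_M$ and rescaling, we obtain $w\in D'$ with no opposite in $D'$. The homotopy
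\[
(v,s)\mapsto\frac{(1-s)v+sw}{\|(1-s)v+sw\|}\qquad(v\in D',\ 0\le s\le1)
\]
is then defined, and it stays in $D'$. It is continuous because each closed cell lies in an apartment together with $w$. Thus $D'$ is contractible.

Let $\Gamma\subset K_y$ be the stabilizer of the $U_y$-orbit of $\tau$. By Clifford theory, an irreducible representation of $K_y$ lying over $\tau$ is induced from a representation $\kappa$ of $\Gamma$ whose constituents on $G_{y,t}$ are $U_y$-conjugate to $\tau$. Since $m$ meets $(y,\tau)$, we can choose $\kappa$ with $m(\Gamma,\kappa)\ne0$.

The finite group $\Gamma/U_y$ acts on $D'$. By (B3), the stabilizer $\Gamma_c$ of a cell $c$ fixes $c$ pointwise. The Hopf trace formula gives $1=\sum_c(-1)^{\dim c}\Ind_{\Gamma_c}^\Gamma1$ in the representation ring of $\Gamma$, where $c$ runs over representatives of the orbits of cells. Tensoring with $\kappa$, we get
\[
m(\Gamma,\kappa)=\sum_c(-1)^{\dim c}\,m(\Gamma_c,\kappa|_{\Gamma_c}).
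\]
So there is a cell $c$ with $m(\Gamma_c,\kappa|_{\Gamma_c})\ne0$. Pick $v\in c$ and put $\lambda=v+\mu$ for $\mu\in\fa_M$ in general position. Then $\lambda\in D(\tau)$, and $\Gamma_c$ fixes $\lambda$. Computing in an apartment of $\cB(M)$, we see that $M_\lambda=M\cap M_v$. This group has smaller dimension than $M$, because $v\notin\fa_M$.

By Proposition \ref{pro:building}(1), there is an element of $K_y$ that fixes $\eta_y$ and moves $\lambda$ into $\fa_L$. After conjugating $\tau$, $\Gamma_c$, $\kappa$ and $\lambda$ by it, we may assume that $\lambda\in\fa_L$. Put $M'=M_\lambda\supset L$ and $y'=y+\epsilon\lambda\in A$. The point $y'$ is $M'$-generic, and $U_y\subset\Gamma_c\subset K_{y'}$ by \eqref{eq:stab}.

Let $\tau_1$ and $\zeta$ be as in Lemma \ref{lem:convex}(2). By \eqref{eq:small}, the group $G_{y',t}$ lies between $G_{y,t+}$ and $G_{y,t}$, so it is normal in $U_y$. Moreover $\zeta$ is trivial on it. By Lemma \ref{lem:split}(3), $\tau_1$ lies over
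\[
\tau'=i_{G_{y',t}}\bigl((\tau_1)_{M'}\bigr).
\]
Hence all constituents of $\kappa$ on $G_{y',t}$ are $U_y$-conjugate to $\tau'$. By $(*)$, $m$ meets $(y',\tau')$. Finally, $(\tau_1)_{M'}$ lies over $(\eta_y)_{M'}=(\eta_{y'})_{M'}$, so $\tau'$ lies over $\eta_{y'}$. The triple $(y',M',\tau')$ contradicts the minimality of $\dim M$.

\medskip
\emph{Step 3: lowering the level.} Choose $\lambda\in D(\tau)$ with $\dim P_\lambda$ minimal. By Step 2 and Lemma \ref{lem:conj}(4), it has an opposite in $D(\tau)$. By Proposition \ref{pro:building}(1) for $\eta_y$, we may conjugate $\tau$ by an element of $K_y$ that fixes $\eta_y$ so that both directions lie in $\fa_L$. They are then $\lambda$ and $-\lambda$. Put $M'=M_\lambda\supset L$.

By Lemma \ref{lem:convex}(2), $\tau$ is $U_y$-conjugate to an $M'$-split $\tau_1$ such that $\theta'=(\tau_1)_{M'}$ lies over $(\eta_y)_{M'}$. The representation $\theta'$ is cuspidal, by the choice of $\lambda$. The representation $(\eta_y)_{M'}$ is polystable, by Theorem \ref{thm:main}(1). So $\theta'$ is stable.

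Choose $t'$ with $0\le t'<t$ and $G_{y,t'+}=G_{y,t}$. Then $(M',y,t',\theta')$ is relevant. The maximality of $\dim L$ forces $M'=L$. But then $\theta'$ lies over $\theta$, hence over $\theta_0$, and so $(y,t')\in\Omega$. This contradicts the minimality of $t$.
\end{proof}

\begin{thebibliography}{AFMO24}
\bibitem[AFMO24]{AFMO} J.~D. Adler, J.~Fintzen, M.~Mishra and K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, preprint, 2024.
\bibitem[Art13]{Art13} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.
\bibitem[Aub95]{Aub95} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. \textbf{347} (1995), 2179--2189; erratum, \textbf{348} (1996), 4687--4690.
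\bibitem[BC13]{BC13} D.~Barbasch and D.~Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. \textbf{135} (2013).
\bibitem[BM89]{BM89} D.~Barbasch and A.~Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. \textbf{98} (1989).
\bibitem[BM93]{BM93} D.~Barbasch and A.~Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. \textbf{6} (1993).
\bibitem[Ber84]{Ber84} J.~Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, in: Lie group representations II, Lecture Notes in Math. 1041, Springer, 1984.
\bibitem[BBK18]{BBK18} J.~Bernstein, R.~Bezrukavnikov and D.~Kazhdan, \emph{Deligne--Lusztig duality and wonderful compactification}, Selecta Math. \textbf{24} (2018).
\bibitem[BT72]{BT72} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES \textbf{41} (1972).
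\bibitem[Ciu18]{Ciu18} D.~Ciubotaru, \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. \textbf{213} (2018).
\bibitem[CMO19]{CMO19} T.~Crisp, E.~Meir and U.~Onn, \emph{A variant of Harish-Chandra functors}, J. Inst. Math. Jussieu \textbf{18} (2019); arXiv:1607.04486.
\bibitem[Dat09]{Dat09} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu \textbf{8} (2009), 261--333.
\bibitem[DeB02]{DeB02} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).
\bibitem[Fin21]{Fin21} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021).
\bibitem[FK26]{FK26} J.~Fintzen and T.~Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
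\bibitem[FKS23]{FKS} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023).
\bibitem[FS25]{FS25} J.~Fintzen and D.~Schwein, \emph{Construction of tame supercuspidal representations in arbitrary residue characteristic}, arXiv:2501.18553.
\bibitem[HL94]{HL94} R.~B. Howlett and G.~I. Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994).
\bibitem[KP23]{KP23} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
\bibitem[Kat93]{Kat93} S.-I. Kato, \emph{Duality for representations of a Hecke algebra}, Proc. Amer. Math. Soc. \textbf{119} (1993).
\bibitem[Kem78]{Kem78} G.~R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).
\bibitem[KY17]{KY17} J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, in: Representation theory, number theory, and invariant theory, Progr. Math. 323, Birkh\"auser, 2017.
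\bibitem[LNY26]{LNY26} B.~Liu, S.~Nie and Z.~Yu, \emph{A geometric construction of supercuspidal representations}, arXiv:2610.34326.
\bibitem[Mor93]{Mor93} L.~Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. \textbf{114} (1993).
\bibitem[MP94]{MP94} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.
\bibitem[MP96]{MP96} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).
\bibitem[SS97]{SS97} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).
\bibitem[Ser05]{Ser05} J.-P. Serre, \emph{Compl\`ete r\'eductibilit\'e}, S\'eminaire Bourbaki, Exp. 932, Ast\'erisque \textbf{299} (2005).
\bibitem[Tad86]{Tad86} M.~Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).
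\bibitem[Vog84]{Vog84} D.~A. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. \textbf{120} (1984).
\bibitem[Yu01]{Yu01} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.
\bibitem[Zel80]{Zel80} A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups, II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).
\end{thebibliography}

\end{document}
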